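\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Mx}{\mathcal{M}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\Pk}{\mathcal{P}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\weak}{\rightharpoonup}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title[3D-DKG with large charge]{Global regularity and bubbling for the Dirac-Klein-Gordon equations with large charge in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q41; 35L70; 35B44}

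\begin{document}

\begin{abstract}
We prove global regularity for solutions of the three-dimensional Dirac-Klein-Gordon system with arbitrarily large charge and arbitrarily large scalar field, in two situations: when the charge is shared among sufficiently many orthogonal spinors, and when a single spinor has a finite rotational symmetry of sufficiently high order. For general smooth data we show that any singularity produces, after boosting and rescaling, a nonzero solution of the massless system whose spinor does not radiate.
\end{abstract}

\maketitle

\section{Introduction}

We study the Dirac-Klein-Gordon system (DKG) for $N \ge 1$ spinors in three space dimensions,
\begin{equation}\label{DKG}
\left\{
\begin{alignedat}{2}
&\D \psi_j = i(\phi - M)\beta\psi_j, \quad 1 \le j \le N, &\qquad\quad &(\D = \partial_t + \alpha\cdot\nabla)
\\
&(\square + m^2)\phi = \textstyle\sum_j \ip{\beta\psi_j}{\psi_j}_{\C^4}, & &(\square = \partial_t^2 - \Delta)
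\end{alignedat}
\right.
\end{equation}
with $C^\infty$ initial data
\begin{equation}\label{data}
  \psi\vert_{t=0} = \psi^0 \in L^2, \qquad \phi\vert_{t=0} = \phi^0, \qquad \partial_t\phi\vert_{t=0} = \phi^1 .
\end{equation}
Here $\psi = (\psi_1,\dots,\psi_N)$, the field $\phi$ is real, $M,m \ge 0$, and in terms of the Pauli matrices,
$$
  \alpha_k = \begin{pmatrix} 0 & \sigma_k \\ \sigma_k & 0 \end{pmatrix},
  \qquad
  \beta = \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}.
$$
The usual DKG system is the case $N=1$. The case $N>1$ is the scalar part of the relativistic mean-field model of $N$ fermions; see \cite{LLRS}. The Gram matrix $\Gamma$ and the charge $Q$,
$$
  \Gamma = \bigl( \ip{\psi_j(t)}{\psi_k(t)}_{L^2} \bigr)_{j,k}, \qquad Q = \operatorname{tr}\Gamma,
$$
are conserved. The energy is conserved too, but it has no sign.

In one dimension, charge conservation gives global solutions for all data (Chadam \cite{Chadam}), and the local theory extends below the charge (see Selberg and Tesfahun \cite{ST}). Gr\"unrock and Pecher \cite{GP} proved global existence in two dimensions. In three dimensions the charge is scale invariant. D'Ancona, Foschi and Selberg \cite{DFS} proved local well-posedness with $\psi^0 \in H^s$ for every $s>0$, and small data lead to global solutions \cite{Wang,BH,CH1,Borges}. For large data the problem is open. Apart from the conditional results of \cite{CH2}, which assume angular regularity and a bound on a space-time norm, global results have been confined to special classes; see Table \ref{Table} and the recent account in \cite{Borges}. In these classes the spinor is either small or close to the Majorana subspace, on which the source $\ip{\beta\psi}{\psi}$ vanishes.

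\begin{table}[h]
\caption{Global solutions of \eqref{DKG} with large data}\label{Table}
\def\arraystretch{1.25}
\begin{tabular}{|r|l|}
\hline
 & Condition on the spinor
\\ \hline
Chadam and Glassey \cite{CG} & Majorana condition
\\ \hline
Bachelot \cite{Bachelot}, Candy and Herr \cite{CH3} & nearly Majorana
\\ \hline
Cai, Dong, Li and Zhao \cite{CDLZ} & small in a weighted Sobolev norm
\\ \hline
Theorem \ref{Thm1} & $\Gamma$ small in operator norm
\\ \hline
Theorem \ref{Thm2} & a finite rotational symmetry
\\ \hline
\end{tabular}
\end{table}

Our first result needs no symmetry and allows any total charge.

\begin{theorem}\label{Thm1}
There is an absolute constant $c>0$ such that, for all $N$, $M$, $m$, the problem \eqref{DKG}, \eqref{data} has a global $C^\infty$ solution whenever the operator norm of the Gram matrix satisfies
$$
  \norm{\Gamma} \le c\,(1+Q)^{-209}.
$$
\end{theorem}

There is no condition on the size of $(\phi^0,\phi^1)$, or of any derivative of $\psi^0$. Fermions obeying the Pauli principle have $\Gamma = (Q/N)\,\mathrm{Id}$. So for every value of $Q$, \emph{all} smooth solutions of this kind are global once $N \ge N_0(Q)$. We have not tried to improve the exponent.

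The second result concerns the usual system. Let $O_\theta$ be the rotation by the angle $\theta$ about the third axis, and put $R_\theta\psi = e^{-\theta\alpha_1\alpha_2/2}\,\psi\circ O_\theta^{-1}$.

\begin{theorem}\label{Thm2}
Let $N=1$. For every $Q$ there is $k_0$ with the following property. Let $k \ge k_0$ be odd, let $\phi^0,\phi^1$ be invariant under $O_{2\pi/k}$, and suppose
$$
  R_{2\pi/k}\psi^0 = -\psi^0, \qquad \norm{\psi^0}_{L^2}^2 \le Q.
$$
Then \eqref{DKG}, \eqref{data} has a global $C^\infty$ solution.
\end{theorem}

Taking $k = 2\abs{j}$, this covers all axisymmetric data with angular momentum $\abs{j} \ge k_0/2$.

The third result holds for arbitrary data. A \emph{frame} is a map $g(x) = x_0 + \ell\Lambda x$, where $\ell>0$ and $\Lambda$ is a proper orthochronous Lorentz transformation, with spinor matrix $S_\Lambda$. We set $g^*\psi = \ell^{3/2}S_\Lambda^{-1}\psi\circ g$ and $g^*\phi = \ell\,\phi\circ g$, and write $\abs{g}$ for the diameter of $g(B)$, where $B$ is the unit ball in $\R^{1+3}$. We denote by $G$ the retarded inverse of $\square$. A \emph{free wave} is an $L^2$ solution of $\D\chi=0$.

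\begin{theorem}\label{Thm3}
Suppose that a solution of \eqref{DKG} with $C_c^\infty$ data has a finite maximal time of existence $T$, and extend $\psi$ by zero outside $0 \le t < T$. Then there are frames $g_n$ with $\abs{g_n} \to 0$, and a strip $-\infty \le T_- < t < T_+ \le \infty$, on which $g_n^*\psi$ converges weakly in $L^2_{\mathrm{loc}}$ to a limit $\Psi \ne 0$. Extended by zero, $\Psi$ has the following properties.
\begin{enumerate}
\item[(a)] It is weakly continuous in $L^2$, with $\norm{\Psi(t)}_{L^2}^2 \le Q$, and in the strip
$$
  \D\Psi = i\Phi\beta\Psi, \qquad \Phi = G\ip{\beta\Psi}{\Psi} \in L^2_{\mathrm{loc}}.
$$
\item[(b)] For a suitable representative of $\Phi$, the quantity $V(\Phi)$ defined in \eqref{V} below is finite near each point of the strip.
\item[(c)] For every free wave $\chi$ we have $\ip{\Psi(t)}{\chi(t)}_{L^2} \to 0$ as $t \to T_\pm$.
\end{enumerate}
\end{theorem}

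Thus global regularity holds, for all masses and all scalar data, below the least charge of a nonzero massless solution satisfying (a)--(c). We do not decide whether such solutions exist, so the unrestricted large data problem remains open. Theorem \ref{Thm3} reduces it to a Liouville theorem.

The general scheme, that dispersed solutions are regular and hence singularities produce bubbles, is that of Sterbenz and Tataru \cite{StT} for wave maps; see also Struwe \cite{Struwe}. That orthogonality improves dispersive estimates is known from Frank, Lewin, Lieb and Seiringer \cite{FLLS}. Our estimates, however, are mostly in physical space. We control the solution through
\begin{equation}\label{V}
  V(a;E) = \sup_z \int_z \abs{a}\,d\tau,
\end{equation}
where $z$ runs over piecewise smooth timelike curves in $E$, and $\tau$ is proper time. The null structure of $\ip{\beta\psi}{\psi}$ enters as an exact identity on light cones (Lemma \ref{CutLemma}), in the spirit of \cite{EM,GS}. By itself, this identity bounds $V(\phi)$ by a multiple of $Q + Q\,V(\phi)$, which is useless for large $Q$. Nor does dispersion make $V(\phi)$ small. The main point is that for dispersed spinors the bound can be made sublinear in $V(\phi)$.

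In Section \ref{Prelim} we state the two propositions and the maximal estimate on which the theorems rest, and collect the basic tools. Theorems \ref{Thm1} and \ref{Thm2} are proved in Section \ref{MainProof}, Theorem \ref{Thm3} in Section \ref{Bubbles}, and the maximal estimate in Section \ref{MaxProof}.

We end with some notation. Points are written $x = (t,\xx)$, and $\rho = \ip{\beta\psi}{\psi}$, summed over the components. Spinor fields may have any finite number of $\C^4$ components. Except in Section \ref{Bubbles}, the constants in $\lesssim$ do not depend on that number. For free waves we write $\norm{\chi} = \norm{\chi(0)}_{L^2}$, and call $\chi$ \emph{regular} if $\chi(0) \in C_c^\infty$. We write $\norm{\cdot}_p$ for the norm of $L^p(\Sph)$. Along a timelike curve, $v$ is the velocity and $\gamma = (1-\abs{v}^2)^{-1/2}$, so $d\tau = dt/\gamma$.

A \emph{slice} is a smooth graph $\Sigma = \{t = h(\xx)\}$ with $\sup\abs{\nabla h} < 1$. Its future is $\Sigma^+$, and
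$$
  \norm{u}_\Sigma^2 = \int_\Sigma \ip{(1-\alpha\cdot\nabla h)u}{u}\,d\xx .
$$
A locally Lipschitz function $f$ is \emph{monotone} if $\partial_t f \ge \abs{\nabla f}$. We then put
$$
  A_f = \partial_t f + \alpha\cdot\nabla f \ge 0, \qquad \abs{df} = \bigl((\partial_t f)^2 - \abs{\nabla f}^2\bigr)^{1/2}.
$$
The \emph{flux} of a spinor field is
$$
  \Fl(u) = \sup\Bigl\{ \int \ip{A_f u}{u}\,dx : f \text{ monotone},\ 0 \le f \le 1 \Bigr\}.
$$
By cutting $f$ off monotonically, one sees that $\Fl(u)$ also bounds this integral when $f$ is only defined on a half-space with spacelike or null boundary. If $\psi$ has charge $Q$ and solves the Dirac equation with a real scalar potential, the divergence theorem gives $\norm{\psi}_\Sigma^2 = Q$ and $\Fl(\psi) \le Q$.

\section{Preliminaries}\label{Prelim}

Let $S = [t_0,t_1]\times\R^3$, and let $\Omega$ be either $S$ or its intersection with a solid backward light cone. Let $\psi$ be a smooth, compactly supported solution on $S$ of
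\begin{equation}\label{Lin}
  \D\psi = i\varphi\beta\psi,
\end{equation}
where $\varphi$ is smooth and real, with $\varphi$ and its gradient bounded. From now on $Q \ge 1$ is an upper bound for the charge. For a slice $\Sigma \subset S$, let $\psi_\Sigma$ be the free wave which equals $\psi$ on $\Sigma$. A \emph{weight} is a bounded, uniformly continuous function $a \ge 0$ on $\Omega$.

We parametrize the backward light cone of $y$ by $x = y - rn$, where $n = (1,\omega)$, $\omega \in \Sph$. Thus
$$
  G\rho(y) = \frac1{4\pi}\iint \rho(y-rn)\,r\,dr\,d\omega .
$$
Put $P_\pm = P_\pm(\omega) = \frac12(1\pm\alpha\cdot\omega)$, so that $\beta P_\pm = P_\mp\beta$. For a free wave $\chi$ define
$$
  I_\chi(y,r,\omega) = \int_0^r P_-\chi(y-r'n)\,dr',
  \qquad
  \Mx[\chi](y) = \Bigl\Vert \sup_{r\,:\,y-rn\in\Omega} \abs{I_\chi(y,r,\cdot)} \Bigr\Vert_4 .
$$

\begin{proposition}\label{MainProp}
Given $C_0$, there is $c_0>0$ such that the following holds. Suppose that $\abs{\varphi} \le \abs{G(\one_S\rho)} + a_1$ on $\Omega$, for a weight $a_1$ with $V(a_1;\Omega) \le C_0Q$, and that
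\begin{equation}\label{Small}
  \norm{\Mx[\psi_\Sigma]}_{L^8(\Omega)} \le c_0Q^{-10} \quad\text{for all slices $\Sigma\subset S$.}
\end{equation}
Then $V(\varphi;\Omega) \lesssim Q^5$. If $\Omega$ and $\varphi$ are invariant under a group of rotations, it suffices to assume \eqref{Small} for invariant slices.
\end{proposition}

\begin{proposition}\label{ContProp}
A smooth solution of \eqref{DKG} on $[0,T)\times\R^3$, with compactly supported data and $V(\phi;[0,T)\times\R^3) < \infty$, extends smoothly beyond $T$.
\end{proposition}

Condition \eqref{Small} will be checked by means of the next estimate. There $e$ has one component, and $\ip{g^*\chi}{e}$ is the vector of its $L^2$ inner products with the components of $g^*\chi$.

\begin{theorem}\label{Thm4}
There is a compact set $\Pk$ of free waves such that, for all regular free waves $\chi$,
$$
  \norm{\Mx[\chi]}_{L^8(\Omega)} \lesssim b_\Omega(\chi)^{1/10}\norm{\chi}^{9/10},
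$$
where, with $g$ running over all frames,
$$
  b_\Omega(\chi) = \sup_{g}\,\sup_{e\in\Pk}\ \min\Bigl(1,\frac{t_1-t_0}{\abs{g}}\Bigr)\frac{\abs{\ip{g^*\chi}{e}}}{1+\dist(0,g^{-1}\Omega)} .
$$
Moreover, if $\Omega$ is bounded and $\chi_n \weak 0$ are regular, then $\Mx[\chi_n] \to 0$ in $L^2(\Omega)$.
\end{theorem}

We now turn to the tools. The first one converts a bound on $V$ into a foliation.

\begin{lemma}\label{TimeLemma}
Let $a$ be a weight with $V(a;\Omega) < L$. Then there is a smooth monotone $f : S \to [0,L]$, equal to $0$ at $t=t_0$ and to $L$ at $t=t_1$, such that $\abs{df}>0$, the level sets of $f$ are slices, and $\abs{df} \ge a$ on $\Omega$. It inherits any rotational symmetry of $a$ and $\Omega$.
\end{lemma}

\begin{proof}
Let $\tilde a = (a+\varepsilon)\one_\Omega$, and let $f_0(x)$ be the supremum of $\int\tilde a\,d\tau$ over timelike curves ending at $x$. Then $\sup f_0 < L$ for small $\varepsilon$. If $y$ is future timelike, $f_0(x+y)-f_0(x)$ is at least the integral of $\tilde a$ along the segment from $x$ to $x+y$.

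Convolve $f_0$ with a rotation invariant mollifier of radius $\delta$, supported in the forward cone. The result $f_1$ is monotone, and $\abs{df_1}$ dominates the mollification of $\tilde a$. Hence $\abs{df_1} \ge a$ on $\Omega\cap\{t \ge t_0+\delta\}$ if $\delta$ is small. Let $\eta_0(t)$ and $\eta_1(t)$ increase from $0$ to $1$ on $[t_0,t_0+\delta]$ and $[t_1-\delta,t_1]$, respectively, and set
$$
  f = \eta_0\bigl(f_1 + \eta_1(\sup f_1 - f_1)\bigr) + \eta_2(t).
$$
Here $\eta_2$ increases from $0$ to $L-\sup f_1$, with $\eta_2'>0$ everywhere and $\eta_2' \ge \sup a$ on the two short intervals.
\end{proof}

Let $\Sigma = \{t=h(\xx)\}$ be a slice. The backward cone of $y \in \Sigma^+$ meets $\Sigma$ where $r = R(\omega)$, say. Define
$$
  \Theta_\Sigma[\chi](y,\omega) = I_\chi(y,R,\omega),
  \qquad
  X_\Sigma[u](y,\omega) = \frac{R\,P_+(1-\alpha\cdot\nabla h)u}{1-\omega\cdot\nabla h}\bigg\vert_{x=y-Rn},
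$$
and let both vanish for $y \notin \Sigma^+$.

\begin{lemma}\label{CutLemma}
Let $\chi,\chi'$ be smooth free waves, and let $u$ be any spinor field on $\Sigma$. Then
\begin{gather}
  \label{Identity}
  4\pi\,G\bigl(\one_{\Sigma^+}\ip{\beta\chi}{\chi'}\bigr) = \int_{\Sph}\ip{\beta X_\Sigma[\chi]}{\Theta_\Sigma[\chi']}\,d\omega,
  \\
  \label{Sobolev}
  \norm{\Theta_\Sigma[\chi]}_4 \lesssim \norm{\Theta_\Sigma[\chi]}_{H^{1/2}(\Sph)} \lesssim \norm{X_\Sigma[\chi]}_{4/3},
  \\
  \label{CutFlux}
  V\bigl(\norm{X_\Sigma[u]}_{4/3}^2;\Omega\bigr) \lesssim \norm{u}_{\Sigma\cap\Omega}^2 \qquad (\Sigma\subset S).
\end{gather}
\end{lemma}

\begin{proof}
Let $K = 1-(\alpha\cdot\omega)\,\alpha\cdot\nabla_\omega$. This is, up to a factor $\beta$, the spin-orbit operator \cite[Section 4.6]{Thaller}. It is a self-adjoint elliptic operator of first order on $\Sph$ with spectrum $\mathbb Z\setminus\{0\}$. It commutes with $\beta$, and $KP_\pm = P_\mp K$.

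On the cone, the equation $P_+\D\chi = 0$ reads $r\partial_rP_+\chi + P_+\alpha\cdot\nabla_\omega\chi = 0$, that is, $\partial_r(rP_+\chi) = KP_-\chi$. Hence
\begin{equation}\label{KI}
  KI_\chi = rP_+\chi .
\end{equation}
For any smooth function $R(\omega)$, the function $\Theta = I_\chi(y,R(\omega),\omega)$ therefore satisfies
\begin{equation}\label{KTheta}
  K\Theta = RP_+\chi - (\alpha\cdot\nabla_\omega R)P_-\chi .
\end{equation}
On the cut with $\Sigma$ we have $(1-\omega\cdot\nabla h)\nabla_\omega R = R\nabla_\perp h$, where $\nabla_\perp h$ is the part of $\nabla h$ orthogonal to $\omega$. So $K\Theta_\Sigma[\chi] = X_\Sigma[\chi]$. Now \eqref{Sobolev} follows from $H^{1/2}(\Sph) \subset L^4$ and its dual.

For \eqref{Identity}, replace $R$ by $\lambda R$, $0 \le \lambda \le 1$, and let $\Theta,\Theta'$ correspond to $\chi,\chi'$. Then
\begin{align*}
  \frac{d}{d\lambda}\int\ip{\beta K\Theta}{\Theta'}\,d\omega
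  &= \int R\bigl(\ip{\beta P_-\chi}{K\Theta'} + \ip{\beta K\Theta}{P_-\chi'}\bigr)\,d\omega
  \\
  &= \int\lambda R^2\ip{\beta\chi}{\chi'}\,d\omega .
\end{align*}
Here we used \eqref{KTheta}. The two terms containing $\nabla_\omega R$ cancel because $\alpha_k\beta+\beta\alpha_k=0$. Integration in $\lambda$ gives \eqref{Identity}.

Finally, let $A = 1-\alpha\cdot\nabla h > 0$. Since $P_+AP_+ = (1-\omega\cdot\nabla h)P_+$, we have
$$
  \abs{X_\Sigma[u]}^2 \le \frac{R^2\ip{Au}{u}}{1-\omega\cdot\nabla h}.
$$
As $y=z(t)$ runs along a timelike curve in $\Omega$, the map $(t,\omega) \mapsto y-Rn \in \Sigma\cap\Omega$ is injective, and $d\xx = R^2(1-v\cdot\omega)(1-\omega\cdot\nabla h)^{-1}dt\,d\omega$. Thus
$$
  \iint\abs{X_\Sigma[u]}^2(1-v\cdot\omega)\,d\omega\,dt \le \norm{u}^2_{\Sigma\cap\Omega}.
$$
As $\int(1-v\cdot\omega)^{-2}d\omega = 4\pi\gamma^2$, H\"older's inequality gives \eqref{CutFlux}.
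\end{proof}

We combine the two lemmas. Let $f$ be as in Lemma \ref{TimeLemma}, put $\Sigma_s = \{f=s\}$, and write $X_s$, $\Theta_s$ for $X_{\Sigma_s}$, $\Theta_{\Sigma_s}$. Suppose $A_fu = a'\beta\psi$ for a scalar function $a'$. Since $\beta A_f^{-1}\beta = \abs{df}^{-2}A_f$, and $ds = (\partial_tf+\omega\cdot\nabla f)\abs{dr}$ along a ray, we find
\begin{equation}\label{Pointwise}
  \ip{A_fu}{u} = \frac{\abs{a'}^2}{\abs{df}^2}\ip{A_f\psi}{\psi},
  \qquad
  \abs{X_s[u]}\,ds = \abs{a'}\abs{P_-\psi}\,r\,\abs{dr}.
\end{equation}
Now assume $\abs{df} \ge \abs{\varphi}$ on $\Omega$, and consider the free waves $e_s = \psi_{\Sigma_s}$ and $\dot e_s = \partial_se_s$. Applying $\D$ to the identity $\psi(x) = e_{f(x)}(x)$ gives
\begin{equation}\label{edot}
  A_f\dot e_s = \D\psi = i\varphi\beta\psi \ \text{ on $\Sigma_s$},
  \qquad\text{hence}\qquad \norm{\dot e_s}^2_{\Sigma_s\cap\Omega} \le Q .
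\end{equation}
On $S$ we have
\begin{equation}\label{rho}
  \rho = \ip{\beta e_0}{e_0} + 2\re\int_0^L\one_{\Sigma_s^+}\ip{\beta\dot e_s}{e_s}\,ds,
\end{equation}
so by \eqref{Identity},
\begin{equation}\label{Rep}
  4\pi\,G(\one_S\rho) = \int\ip{\beta X_0[e_0]}{\Theta_0[e_0]}\,d\omega
  + 2\re\int_0^L\!\!\int\ip{\beta X_s[\dot e_s]}{\Theta_s[e_s]}\,d\omega\,ds .
\end{equation}

The last term leads us to the following quantity, for a timelike curve $z$ and $a \ge 0$:
$$
  \Tr(a,u,\chi) = \int_{y\in z}\iint \bigl(a\abs{P_-u}\bigr)(y-rn)\,\abs{I_\chi(y,r,\omega)}\,r\,dr\,d\omega\,d\tau .
$$
We first estimate it when a plane separates the curve from the support of $a$.

\begin{lemma}\label{SepLemma}
Let $z$ be a timelike curve in $\{t>0\}$. Then
\begin{equation}\label{Far}
  \int_z G\bigl(\one_{t<0}\abs{\ip{\beta u}{u}}\bigr)\,d\tau \lesssim \Fl(u).
\end{equation}
Suppose further that $a$ vanishes for $t>0$, and that $\chi$ is a smooth solution of $\D\chi=0$ on an open set containing the causal past of $z$, extended by zero. Then
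\begin{equation}\label{Sep}
  \Tr(a,u,\chi) \lesssim \norm{a}_{L^4(\R^{1+3})}\Fl(u)^{1/2}\Fl(\chi)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Prolong $z$ by straight half-lines, and use the coordinates $x = z(t)-rn$. Write $r = t+\sigma$, so that $-\sigma$ is the time coordinate of $x$. Then $dx = (1-v\cdot\omega)r^2\,dt\,d\sigma\,d\omega$. As a function of $x$, the parameter $t$ is monotone, with $A_t = 2P_-/(1-v\cdot\omega)$. For $t,\sigma>0$ put
$$
  p_u^2 = \int\abs{P_-u}^2r^2\,d\omega, \qquad
  q_u^2 = \int\abs{u}^2(1-v\cdot\omega)r^2\,d\omega, \qquad
  \varpi = \min\Bigl(\frac t\sigma,\frac\sigma t\Bigr)^{1/4}.
$$
Test the flux with increasing functions of $t$, and with the bounded function $h(t/\sigma)$, where $h(0)=0$ and $sh'(s) = \min(s,1/s)^{1/4}$. This gives
\begin{equation}\label{pq}
  \operatorname*{ess\,sup}_t\int p_u^2\,d\sigma + \iint\varpi\Bigl(\frac{p_u^2}{t} + \frac{q_u^2}{\sigma}\Bigr)\,d\sigma\,dt \lesssim \Fl(u).
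\end{equation}
Since $1/r \le \varpi/\sqrt{t\sigma}$ and $1-v\cdot\omega \ge \gamma^{-2}/2$, it follows that
\begin{equation}\label{pq2}
  \iint\norm{P_-u}_2\norm{u}_2\,r\,d\sigma\,d\tau \lesssim \iint\frac{p_uq_u}{r}\,d\sigma\,dt \lesssim \Fl(u).
\end{equation}
This proves \eqref{Far}, because $\abs{\ip{\beta u}{u}} \le 2\abs{P_-u}\abs{u}$.

Next let $J(t) = \sup_{r \ge t}\norm{I_\chi(z(t),r,\cdot)}_4$. By \eqref{KI},
$$
  \Bigl\vert\partial_r\bigl\Vert\abs{K}^{1/2}I_\chi\bigr\Vert_2^2\Bigr\vert \le 2r\norm{\chi}_2\norm{P_-\chi}_2 .
$$
The value $r=t$ corresponds to the plane $\{t=0\}$, where \eqref{Sobolev} and \eqref{CutFlux} apply. With \eqref{pq2} we get $\int J^2\,d\tau \lesssim \Fl(\chi)$.

Since $\norm{a}_4^4 \lesssim \gamma^2r^{-2}\int a^4(1-v\cdot\omega)r^2\,d\omega$, H\"older's inequality now gives
$$
  \Tr \le \iint\norm{a}_4\,p_u\,J\,\frac{d\sigma\,dt}{\gamma}
  \lesssim \norm{a}_{L^4(\R^{1+3})}\biggl(\int\Bigl(\frac{J^2}{\gamma}\Bigr)^{2/3}\int\frac{p_u^{4/3}}{r^{2/3}}\,d\sigma\,dt\biggr)^{3/4}.
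$$
Here
$$
  \int\frac{p_u^{4/3}}{r^{2/3}}\,d\sigma
  \le \Bigl(\int p_u^2\,d\sigma\Bigr)^{1/3}\Bigl(\int\frac{\varpi p_u^2}{t}\,d\sigma\Bigr)^{1/3}\Bigl(\int\frac{t\,d\sigma}{\varpi r^2}\Bigr)^{1/3},
$$
and the last factor is an absolute constant. H\"older's inequality in $t$ and \eqref{pq} yield \eqref{Sep}.
\end{proof}

\section{Proof of Theorems \ref{Thm1} and \ref{Thm2}}\label{MainProof}

\subsection{An estimate for $\Tr$}

The second inequality below is what makes large charges accessible.

\begin{lemma}\label{TLemma}
Let $z$ be a timelike curve in $\Omega$, let $\chi$ be a smooth free wave, and let $a$ be a weight, extended by zero. Then for every integer $\nu \ge 1$,
\begin{align}
  \label{T1}
  \Tr(a,\psi,\chi) &\lesssim V(a;\Omega)\,Q^{1/2}\norm{\chi},
  \\
  \label{T2}
  \Tr(a,\psi,\chi) &\lesssim \bigl(\nu^{-1/2}V(a;\Omega) + \nu\norm{a}_{L^4(\Omega)}\bigr)Q^{1/2}\norm{\chi}.
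\end{align}
\end{lemma}

\begin{proof}
Take $f$ from Lemma \ref{TimeLemma} and $u = aA_f^{-1}\beta\psi$. By \eqref{Pointwise}, \eqref{Sobolev} and \eqref{CutFlux},
$$
  \Tr = \int_0^L\int_z\int\abs{X_s[u]}\abs{\Theta_s[\chi]}\,d\omega\,d\tau\,ds \lesssim LQ^{1/2}\norm{\chi}.
$$
This proves \eqref{T1}.

For \eqref{T2}, write $n\cdot x = t-\omega\cdot\xx$. In polar coordinates, Fourier inversion shows that the free waves are exactly the functions
\begin{equation}\label{Plane}
  \chi(x) = \int_{\Sph}\int_\R e^{-i\lambda\,n\cdot x}Z(\lambda,\omega)\,\lambda\,d\lambda\,d\omega,
  \qquad Z = P_+(\omega)Z \in L^2(\R\times\Sph),
\end{equation}
and that $\norm{\chi}$ is a constant multiple of $\norm{Z}_{L^2}$. Equivalently, $\chi(x) = i\int(\partial_1\widehat Z)(n\cdot x,\omega)\,d\omega$, where $\widehat Z$ is the Fourier transform in $\lambda$.

Divide the curve by points $z_0,\dots,z_\nu$ so that each of the disjoint bands
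$$
  \{(\xi,\omega) : n\cdot z_{j-1} < \xi < n\cdot z_j\}
$$
carries at most the fraction $1/\nu$ of $\Vert\widehat Z\Vert_{L^2}^2$. Restricting $\widehat Z$ to this band gives a free wave $\chi_j$ with $\norm{\chi_j} \le \nu^{-1/2}\norm{\chi}$. It equals $\chi$ in the open double cone $D_j$ with tips $z_{j-1}$ and $z_j$. Let $y$ lie on the $j$-th arc, and let $x = y-rn$. There are two cases.

\subsubsection*{Case 1: $x \in D_j$}
Then $I_\chi = I_{\chi_j}$. Apply \eqref{T1} to mollifications of $\chi_j$ and to weights increasing to $a\one_{D_j}$. The total contribution is
$$
  \lesssim \sum_j V(a;D_j)\,Q^{1/2}\nu^{-1/2}\norm{\chi}.
$$
Timelike curves in consecutive sets $D_j$ can be joined through the points $z_j$, so $\sum_jV(a;D_j) \le V(a;\Omega)$.

\subsubsection*{Case 2: $x \notin D_j$}
Translate $z_{j-1}$ to the origin. Then $y$ lies in the open forward cone, and $x$ does not. It suffices to bound this contribution by $C\norm{a}_{L^4}Q^{1/2}\norm{\chi}$ for each $j$. The part where $x$ has negative time is covered by \eqref{Sep}. Up to a null set, the rest lies in the two half-spaces $t\pm x_1>0$.

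Consider the first of these. Let $\xi = t+x_1$, $\xi' = t-x_1$, $x_\perp = (x_2,x_3)$, and apply the map
$$
  (\xi,\xi',x_\perp) \mapsto \bigl(-1/\xi,\ \xi'-\abs{x_\perp}^2/\xi,\ x_\perp/\xi\bigr).
$$
It is conformal with factor $\varkappa = 1/\xi$, preserves the time orientation, and takes $\{\xi>0\}$ onto the past half-space $\{\xi<0\}$. We transform $a$ with the factor $\varkappa^{-1}$ and spinors with $\varkappa^{-3/2}$. This preserves $\norm{a}_{L^4}$, the equation $\D\chi=0$, and the flux bounds.

It also preserves $\Tr$. Indeed, $r\,dr\,d\omega = 2\delta((y-x)^2)\,dx$, where the square is Minkowskian, and $2\abs{P_-\psi}^2$ is the Dirac current contracted with $n$. The product $\abs{P_-\psi}\abs{I_\chi}$ does not depend on the normalization of the affine parameter, so on the image ray we may use the parameter $\int\varkappa^2dr$. The change of spin connection along the ray acts on the component $P_-\chi$ as a scalar, since Clifford multiplication by $n$ has square zero. So the five factors
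$$
  d\tau, \qquad \delta((y-x)^2)\,dx, \qquad a, \qquad \abs{P_-\psi}, \qquad \abs{I_\chi}
$$
are multiplied by $\varkappa(y)$, $\varkappa(x)^3/\varkappa(y)$, $\varkappa(x)^{-1}$, $\varkappa(x)^{-2}$ and $1$, whose product is $1$.

After the transformation, $y$ lies in $\{\xi'>0\}$ and $x$ in $\{\xi'\le0\}$. Compact subsets of these two sets are separated by a spacelike plane. So \eqref{Sep}, Lorentz invariance and monotone convergence give the required bound. The other half-space is treated in the same way.
\end{proof}

\subsection{Proof of Proposition \ref{MainProp}}

Put $\eta = c_0Q^{-10}$ and $L = V(\varphi;\Omega)+1$, and apply Lemma \ref{TimeLemma} with $a = \abs{\varphi}$. We shall use \eqref{Small} only for the resulting slices $\Sigma_s$, which explains the last sentence of the proposition. The formula \eqref{Rep} is used twice.

First, $\norm{\Theta_s[e_s]}_4 \le \Mx[e_s]$ on $\Omega$. Hence $\abs{G(\one_S\rho)} \le \eta^{1/2}\Phi_1 + \eta^{-1/2}\Phi_2$, where
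$$
  \Phi_1 = \norm{X_0[e_0]}_{4/3}^2 + \int_0^L\norm{X_s[\dot e_s]}_{4/3}^2\,ds,
  \qquad
  \Phi_2 = \Mx[e_0]^2 + \int_0^L\Mx[e_s]^2\,ds .
$$
By \eqref{CutFlux}, \eqref{edot} and \eqref{Small}, we have $V(\Phi_1;\Omega) \lesssim LQ$ and $\norm{\Phi_2}_{L^4(\Omega)} \lesssim L\eta^2$. Setting $a_2 = \min(\abs{\varphi},\eta^{-1/2}\Phi_2)$, we obtain
\begin{equation}\label{Split}
  \abs{\varphi} \le a_1 + \eta^{1/2}\Phi_1 + a_2,
  \qquad V(a_2;\Omega) \le L, \qquad \norm{a_2}_{L^4(\Omega)} \lesssim L\eta^{3/2}.
\end{equation}

Second, divide $[0,L]$ into intervals of length at most $\delta \le 1$, at the multiples of $\delta$. Let $s'$ be the left endpoint of the interval containing $s$. The flux of a free wave through $\Sigma_s\cap\Omega$ decreases with $s$, so \eqref{edot} gives
$$
  \norm{e_s-e_{s'}}_{\Sigma_s\cap\Omega} \le \delta Q^{1/2}.
$$
Regard $\chi = (e_0,e_\delta,e_{2\delta},\dots)$ as a single free wave with many components. Then $\norm{\chi}^2 \le 2LQ/\delta$ and $\abs{\Theta_s[e_{s'}]} \le \abs{\Theta_s[\chi]}$. Replace $\Theta_s[e_s]$ by $\Theta_s[e_{s'}]$ in \eqref{Rep}, and estimate the error by \eqref{Sobolev} and \eqref{CutFlux}. In view of \eqref{Pointwise}, we get for every timelike curve $z$ in $\Omega$
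$$
  \int_z\abs{G(\one_S\rho)}\,d\tau \le C\bigl(Q + \delta LQ + \Tr(\abs{\varphi},\psi,\chi)\bigr).
$$
Choose $\delta = 1/(2CQ)$, so that $Q^{1/2}\norm{\chi} \lesssim L^{1/2}Q^{3/2}$. Apply \eqref{T1} to the first two terms in \eqref{Split}, and \eqref{T2} with $\nu \sim 1/\eta$ to the third. This gives
$$
  \Tr(\abs{\varphi},\psi,\chi) \lesssim L^{1/2}Q^{3/2}\bigl(Q + \eta^{1/2}LQ\bigr).
$$
Taking the supremum over $z$ and absorbing the term $L/2$, we conclude that
\begin{equation}\label{Boot}
  L^{1/2} \le C_1Q^{5/2}\bigl(1+\eta^{1/2}L\bigr).
\end{equation}
Choose $c_0$ so that $9C_1^2Q^5\eta^{1/2} \le 1$. Then \eqref{Boot} shows that $L \le 9C_1^2Q^5$ implies $L \le 4C_1^2Q^5$. The hypotheses persist when $t_1$ is decreased, $L$ depends continuously on $t_1$, and $L \to 1$ as $t_1 \to t_0$. Hence $L \le 4C_1^2Q^5$. \qed

\subsection{Proof of Proposition \ref{ContProp}}

For a solution of \eqref{DKG} we have \eqref{Lin} with
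\begin{equation}\label{Mass}
  \varphi = \phi-M = G(\one_{t>0}\rho) + \varphi_* .
\end{equation}
The retarded fundamental solutions of $\square+m^2$ and $\square$ differ by a bounded function supported in the forward cone. So $\varphi_*$ is a smooth function, bounded with all derivatives for $0 \le t \le T$, plus the convolution of $\one_{t>0}\rho$ with such a kernel. In particular, $\varphi_*$ is bounded on $[0,T)\times\R^3$.

Fix a point $p$ at time $T$. On the part of its backward cone where $t>t_0$, the quantity $V(\varphi)$ tends to zero as $t_0 \to T$. Otherwise we could join arbitrarily many curves, each contributing a fixed amount. By \eqref{edot}, it follows that on every time section of this part of the cone, $\psi$ is close in $L^2$ to the bounded function $e_0$. So the charge in the cone tends to zero at the tip. Given $q>0$, we can therefore choose $\Omega$, with vertex directly above $p$, whose base carries charge at most $q$.

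We show by induction that, for small $q$ and each spatial multi-index $\kappa$, the quantities $V(\partial^\kappa\varphi;\Omega)$ and $\norm{\partial^\kappa\psi}_{L^2(\Omega\cap\{t=t_1\})}$ stay bounded as $t_1 \to T$. Let $C_\kappa$ denote constants which depend on the bounds of lower order and on the solution up to time $t_0$, but not on $t_1$. Put
$$
  L = V(\varphi;[0,T)\times\R^3)+2, \qquad Y = 1+V(\partial^\kappa\varphi;\Omega),
$$
and apply Lemma \ref{TimeLemma} to
$$
  a = \abs{\varphi} + Y^{-1}\abs{\partial^\kappa\varphi} + C_\kappa^{-1}\sum_{0<\abs{\kappa'}<\abs{\kappa}}\vert\partial^{\kappa'}\varphi\vert .
$$
For a derivative $u$ of $\psi$, let $u_s$ be the free wave equal to $u$ on $\Sigma_s$, so that $A_f\dot u_s = \D u$ there. The term $i\varphi\beta u$ in $\D u$ drops out of the charge identity for $u$. Using \eqref{Pointwise} for the remaining terms, we find successively that
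$$
  \norm{u_s}_{\Sigma_s\cap\Omega} + \norm{\dot u_s}_{\Sigma_s\cap\Omega} \lesssim
  \begin{cases}
  C_\kappa & \text{if $u$ has order less than $\abs{\kappa}$,}
  \\
  C_\kappa + LYq^{1/2} & \text{if $u = \partial^\kappa\psi$,}
  \end{cases}
$$
while for $u=\psi$ the bound is $q^{1/2}$. The polarized form of \eqref{Rep}, with \eqref{Sobolev} and \eqref{CutFlux}, then gives
$$
  V\bigl(G(\one_S\partial^\kappa\rho);\Omega\bigr) \lesssim C_\kappa + L^2qY .
$$
The sources before time $t_0$ contribute a bounded function, and $\abs{\partial^\kappa\varphi_*} \lesssim C_\kappa + m^2TLqY$ on $\Omega$. Altogether,
$$
  Y \le C_\kappa + C(L^2+m^2T^2L)\,qY .
$$
For small $q$, independent of $\kappa$, this closes the induction.

Finitely many such sets $\Omega$ cover the support of $\psi$ near time $T$. Hence all Sobolev norms of $\psi$, and then of $\phi$, stay bounded, and the classical local theory continues the solution. \qed

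\subsection{Conclusion of the proofs}\label{Conclusion}

Multiplying the data by a radial cutoff preserves the hypotheses of both theorems. By finite speed of propagation and time reversal, it is therefore enough to consider compactly supported data and $t>0$. We replace $Q$ by $1+Q$.

Suppose the maximal time $T$ is finite. Choose $t_0$ with $(T-t_0)\sup\abs{\varphi_*} \le 1$, and let $\Omega = S$ with $t_1<T$. By \eqref{Mass} and \eqref{Far}, the first hypothesis of Proposition \ref{MainProp} holds with an absolute constant $C_0$. By Theorem \ref{Thm4}, the second holds if
\begin{equation}\label{eps}
  b_\Omega(\psi_\Sigma) \le \varepsilon_0 := c_1Q^{-209/2}
\end{equation}
for all relevant slices, where $c_1>0$ is absolute. If this is so for all $t_1<T$, then Propositions \ref{MainProp} and \ref{ContProp} contradict the maximality of $T$.

In Theorem \ref{Thm1}, the free wave $g^*\psi_\Sigma$ has Gram matrix $\Gamma$ for every frame and every slice. Hence $\abs{\ip{g^*\psi_\Sigma}{e}} \le \norm{\Gamma}^{1/2}\norm{e}$, and \eqref{eps} follows.

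In Theorem \ref{Thm2}, the symmetry persists by uniqueness, so $R_{2\pi/k}\psi_\Sigma = -\psi_\Sigma$ for invariant slices. Suppose \eqref{eps} fails for arbitrarily large $k$. As $\Pk$ is compact, we then have $\theta_n = 2\pi/k_n \to 0$, frames $g_n$, and bounded free waves $\chi_n$, such that
$$
  R_{\theta_n}\chi_n = -\chi_n, \qquad g_n^*\chi_n \weak \chi \ne 0.
$$
Conjugation by $g_n$ turns the rotation into $e^{Y_n}$, with $Y_n$ in the Poincar\'e algebra, and $e^{Y_n}$ changes the sign of $g_n^*\chi_n$. In the affine $5\times5$ representation, $Y_n^3 = -\theta_n^2Y_n$, so
\begin{equation}\label{Powers}
  e^{lY_n}-e^{-lY_n} = 2\theta_n^{-1}\sin(l\theta_n)\,Y_n .
\end{equation}

The matrix coefficients of the Poincar\'e group on free waves vanish at infinity. It suffices to check this for smooth profiles $Z$ in \eqref{Plane} with compact support in $\lambda \ne 0$. If the Lorentz parts diverge, the overlap of the Fourier supports tends to zero in measure. If only the translations diverge, one uses the decay of smooth free waves.

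If $Y_n \to Y$ along a subsequence, then $Y^3=0$ and $e^Y\chi = -\chi$. So $Y \ne 0$, and $e^{lY} \to \infty$ as $l \to \infty$, while $e^{lY}\chi = \pm\chi$. This is impossible. If $Y_n \to \infty$, then by \eqref{Powers} the waves $e^{lY_n}\chi$, $l=1,2,\dots$, are asymptotically orthogonal as $n\to\infty$. The inner product of each with $g_n^*\chi_n$ tends to $\pm\norm{\chi}^2$, which contradicts Bessel's inequality. This proves Theorems \ref{Thm1} and \ref{Thm2}. \qed

\section{Proof of Theorem \ref{Thm3}}\label{Bubbles}

Extend $\psi$ and $\rho$ by zero outside $0 \le t<T$, and let $w = G\rho$, so that $\varphi = w+\varphi_*$. For a sequence of frames with $\abs{g_n} \to 0$, put
$$
  \psi_n = g_n^*\psi, \qquad \rho_n = \ip{\beta\psi_n}{\psi_n}, \qquad w_n = g_n^*w = G\rho_n .
$$
Then $\Fl(\psi_n) \le Q$, $\norm{\psi_n(t)}_{L^2}^2 \le Q$, and $g_n^*\varphi_* \to 0$ uniformly. In this section constants may depend on $Q$ and $N$.

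\subsection{A priori bounds}

Let $G_R$ be the part of $G$ where $R \le r \le 2R$. We claim that
\begin{equation}\label{Lp}
  \bigl\Vert G_R\abs{\rho_n}(t)\bigr\Vert_{L^p(\R^3)} \lesssim R^{3/p-1}, \qquad 2 \le p \le 4 .
\end{equation}
Indeed, the Dirac current is conserved and causal, and its Minkowski length dominates $\abs{\rho}$. Add a small constant to its time component and follow the integral curves. This bounds $\abs{\rho_n}\,dx$ by a superposition, of total mass at most $2Q$, of the measures $d\tau$ on timelike curves. The retarded potential of one such measure is $(4\pi\gamma r(1-v\cdot\omega))^{-1}$, and at fixed time $d\xx = (1-v\cdot\omega)r^2\,dr\,d\omega$. Since $\gamma^{-p}\int(1-v\cdot\omega)^{1-p}d\omega \lesssim 1$ for $2 \le p \le 4$, Minkowski's inequality gives \eqref{Lp}.

Summing over dyadic $R$, we see that $w_n$ is bounded in $L^{5/2}_{\mathrm{loc}}$, so $w_n\psi_n$ is bounded in $L^{10/9}_{\mathrm{loc}}$. We also get $\norm{w_n(t)}_{L^2(E)} \lesssim \abs{E}^{1/6}$ for measurable $E \subset \R^3$.

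Now let $\chi$ be a regular free wave. It is supported where $\bigl\vert\abs{t}-\abs{\xx}\bigr\vert \lesssim 1$, and with $\omega = \xx/\abs{\xx}$ it satisfies $\chi = O(\abs{t}^{-1})$ and $P_\mp\chi = O(t^{-2})$ as $t \to \pm\infty$. Hence
$$
  \abs{\ip{\beta\psi_n}{\chi}} \lesssim \abs{t}^{-1}\abs{P_\mp\psi_n} + t^{-2}\abs{\psi_n}.
$$
Testing the flux with functions of $t\mp\abs{\xx}$ bounds $P_\mp\psi_n$ in space-time $L^2$ on the corresponding half of the support of $\chi$. On that support, $w_n(t)$ has $L^2$ norm $O(\abs{t}^{1/3})$. Thus, uniformly in $n$,
\begin{equation}\label{Tail}
  \int_{\abs{t}>R}\abs{w_n}\abs{\ip{\beta\psi_n}{\chi}}\,dx \le C_\chi R^{-1/6}.
\end{equation}

In the original coordinates, $\chi$ is supported at each time in a spherical shell of thickness $O(\abs{g_n})$. So its integrals against $\psi(0)$, against $\varphi_*\beta\psi$, and against the weak limit $\psi(T)$, all tend to zero absolutely. This use of the fixed function $\psi(T)$ is modelled on \cite{ESS}. The divergence theorem now gives
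\begin{equation}\label{NoRad}
\begin{aligned}
  \ip{\psi_n(t)}{\chi(t)}_{L^2}
  &= i\int_{t'<t}w_n\ip{\beta\psi_n}{\chi}\,dx' + o(1)
  \\
  &= -i\int_{t'>t}w_n\ip{\beta\psi_n}{\chi}\,dx' + o(1).
\end{aligned}
\end{equation}

\subsection{Singular points}

A slab in a boosted frame need not lie in $\{t<T\}$, so we modify the solution. Given $T'<T$, let $\tilde\psi$ solve \eqref{Lin} on $\R^{1+3}$ with data $\psi^0$ and potential $\zeta(t)\varphi$. The cutoff $\zeta$ is supported in the interval of existence, is fixed for $t \le 0$, equals $1$ on $[0,T']$, and vanishes for $t \ge T'+\delta'$. As $\delta' \to 0$, we have $\tilde\psi-\psi \to 0$ uniformly for $0 \le t \le T'+\delta'$, and the layer $T'<t<T'+\delta'$ contributes $o(1)$ in norm to every $\tilde\psi_\Sigma$. We always take $\delta'$ so small, depending on $n$ and $T'$, that these errors are negligible. As in \eqref{NoRad}, for any slices $\Sigma_n$ and any times $T_n'<T$,
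\begin{equation}\label{Test}
  \ip{g_n^*\tilde\psi_{\Sigma_n}}{\chi} = i\int_{E_n}w_n\ip{\beta\psi_n}{\chi}\,dx + o(1),
  \qquad g_nE_n = \{0<t<T_n'\}\setminus\Sigma_n^+ .
\end{equation}

\begin{lemma}\label{ActiveLemma}
There are $\varepsilon_1, C_2>0$ with the following property. Suppose that $\abs{g_n} \to 0$, and that $\vert\ip{g_n^*\tilde\psi_{\Sigma_n}}{e_n}\vert \ge \varepsilon_0$ with $e_n \in \Pk$. Then for large $n$ there is a unit ball within distance $C_2$ of the origin on which the $H^{-1}$ norm of $\psi_n$ is at least $\varepsilon_1$.
\end{lemma}

\begin{proof}
We make three changes, each costing at most $\varepsilon_0/8$. First we replace $e_n$ by one of finitely many regular waves $\chi$. Next we restrict the integral in \eqref{Test} to $\abs{t}<R$, using \eqref{Tail}. Finally we replace the indicator function of $E_n\cap\{\abs{t}<R\}$ by a smooth function $\vartheta_n$, supported in that set, with derivatives bounded uniformly in $n$. This is possible because the set is bounded by $1$-Lipschitz graphs, and $w_n\psi_n$ is bounded in $L^{10/9}_{\mathrm{loc}}$. By the Dirac equation, the resulting integral is
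$$
  -\int\ip{\psi_n}{\D(\vartheta_n\chi)}\,dx+o(1).
$$
A partition of unity finishes the proof.
\end{proof}

Call a sequence of frames \emph{active} if $\abs{g_n} \to 0$ and $\norm{\psi_n}_{H^{-1}(B)} \ge \varepsilon_1$. Active sequences exist. Indeed, by Section \ref{Conclusion}, condition \eqref{eps} must fail for $t_0$ arbitrarily close to $T$. The frames responsible have $\abs{g} \lesssim T-t_0$, and Lemma \ref{ActiveLemma} applies to them. For an active sequence, the time coordinate of $g_n(0)$ tends to $T$, since $\psi$ is bounded up to any earlier time.

Call a point $x$ \emph{singular} for an active sequence if, along a subsequence, there are frames $h_n$ such that $h_n(B)$ shrinks to $x$ and $(g_nh_n)$ is active. A diagonal argument shows that the singular set is closed.

Suppose $x$ is not singular. We claim that there is a truncated backward cone $\Omega$, with $x$ in its interior, such that
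\begin{equation}\label{Regular}
  V\bigl(g_n^*(\zeta\varphi);\Omega\bigr) \lesssim 1 \quad\text{for all large $n$ and all $T'<T$.}
\end{equation}
We apply Proposition \ref{MainProp} to $g_n^*\tilde\psi$. Its first hypothesis again follows from \eqref{Mass} and \eqref{Far}. Suppose that \eqref{eps} failed on arbitrarily small sets $\Omega$ around $x$, for arbitrarily large $n$. By the definition of $b_\Omega$, the frames $h$ responsible would satisfy $\abs{h} \lesssim \operatorname{diam}\Omega$ and $\dist(0,h^{-1}\Omega) \lesssim 1$. Lemma \ref{ActiveLemma}, applied to the frames $g_nh$, would then make $x$ singular. This proves \eqref{Regular}.

\subsection{Choice of the frames}

Let $B_R$ be the ball of radius $R$ in $\R^{1+3}$, and let $Q_0$ be the infimum, over all active sequences, of
$$
  \lim_{R\to\infty}\limsup_{n\to\infty}\Fl(\one_{B_R}\psi_n).
$$
By a diagonal argument the infimum is attained. Fix a minimizing sequence; its subsequences are minimizing too. We may assume that $\psi_n \weak \Psi$ in $L^2_{\mathrm{loc}}$ and $w_n\beta\psi_n \weak U$ in $L^{10/9}_{\mathrm{loc}}$. Then $\Psi \ne 0$ and $\D\Psi = iU$. By \eqref{Tail} and \eqref{NoRad}, $\Psi$ is weakly continuous in $L^2$, and
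\begin{equation}\label{Infinity}
  \ip{\Psi(t)}{\chi(t)}_{L^2} \to 0 \quad\text{as $t \to \pm\infty$, for every free wave $\chi$.}
\end{equation}

Let $x$ be singular, and pass to the corresponding subsequence. The flux is invariant under frames, and $(g_nh_n)$ is active. Hence
$$
  \liminf_{n\to\infty}\Fl(\one_{E}\psi_n) \ge Q_0
$$
for every neighbourhood $E$ of $x$. Let $E'$ be a compact set which is spacelike to $x$. If $E$ is small, then
$$
  \Fl(\one_E\psi_n) + \Fl(\one_{E'}\psi_n) \le \Fl(\one_{E\cup E'}\psi_n).
$$
To see this, combine test functions $f,f'$ into $\max(\eta f,\eta'f')$. Here $\eta$ is monotone, with values in $[0,1]$, equal to $1$ near $E$ and to $0$ near $E'$, and $\eta'$ has the two roles reversed. By minimality, we conclude that
\begin{equation}\label{Spacelike}
  \psi_n \to 0 \quad\text{in $L^2_{\mathrm{loc}}$ on the region spacelike to $x$.}
\end{equation}
In particular $\Psi$ vanishes on that region, and by weak continuity $\Psi(t)=0$ at the time of $x$.

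It also follows that every singular point is causally related to any fixed point in the support of $\Psi$. So the set of times of singular points is closed. Let $(T_-,T_+)$ be a component of its complement on which $\Psi \ne 0$. Then (c) follows from \eqref{Infinity} at an infinite endpoint, and from $\Psi(T_\pm)=0$ at a finite one. From now on we set $\Psi=0$ outside this strip.

\subsection{Passage to the limit}

We first note the following fact. Let $\chi_n \weak \chi$, where the $\chi_n$ are regular free waves. Let $F_n \subset \{t>t_0\}$ be futures of $1$-Lipschitz graphs, with $\one_{F_n} \to \one_F$ almost everywhere. Then
\begin{equation}\label{WeakCont}
  G\bigl(\one_{F_n}\ip{\beta\chi_n}{\chi_n}\bigr) \to G\bigl(\one_F\ip{\beta\chi}{\chi}\bigr) \quad\text{in $L^1_{\mathrm{loc}}$.}
\end{equation}
By approximation we may assume that the graphs are slices. Write $\chi_n = \chi_n'+\chi_n''$ with regular terms, where $\chi_n' \to \chi$ in norm. By \eqref{Identity}, each term containing $\chi_n''$ is bounded by $\Mx[\chi_n'']$ times a factor of the form $\norm{X}_{4/3}$. The former tends to zero in $L^2_{\mathrm{loc}}$ by Theorem \ref{Thm4}. The latter is bounded in $L^2_{\mathrm{loc}}$, by \eqref{CutFlux} applied to vertical lines. This proves \eqref{WeakCont}.

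Next, let $\Omega$ be as in \eqref{Regular}, and let $E \subset \Omega$ be a small parallelepiped in the strip with spacelike faces. We claim that
\begin{equation}\label{LocalConv}
  G(\one_E\rho_n) \to G\bigl(\one_E\ip{\beta\Psi}{\Psi}\bigr) \quad\text{in $L^1_{\mathrm{loc}}$.}
\end{equation}
Let $H_n = g_n^{-1}\{t<T_n'\}$, with $T_n'$ so close to $T$ that $\psi_n-\one_{H_n}g_n^*\tilde\psi \to 0$ in $L^2(\Omega)$. Use \eqref{Regular} to construct $f$ and $e_s$ for $g_n^*\tilde\psi$. By \eqref{edot}, on each of the $O(1/\delta)$ disjoint layers $l\delta \le f<(l+1)\delta$, this field differs from $e_{l\delta}$ by $O(\delta)$ in $L^2(\Omega)$. So $\psi_n$ is within $O(\delta^{1/2})+o(1)$ in $L^2(\Omega)$ of
$$
  \sum_l\one_{H_n}\one_{\{l\delta \le f<(l+1)\delta\}}\,e_{l\delta}.
$$
The indicator functions here, multiplied by $\one_E$, are finite linear combinations of indicators of sets like $F_n$. For fixed $\delta$ we pass to a subsequence on which these sets converge and the free waves converge weakly, and apply \eqref{WeakCont}. Since $G$ maps $L^1(E)$ boundedly into $L^1_{\mathrm{loc}}$, letting $\delta \to 0$ gives \eqref{LocalConv}.

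If $T_-=-\infty$, let $W$ be the whole strip. Otherwise pick a singular point $x_-$ at time $T_-$, pass to its subsequence, and let $W$ be the part of the strip inside the open forward cone of $x_-$. By \eqref{Spacelike}, $\Psi$ and $U$ vanish almost everywhere on the rest of the strip.

Consider the backward light cones issuing from a compact subset of $W$. By \eqref{Lp}, the parts $r>R$ contribute $O(R^{-1/4})$ to $w_n$. These cones do not meet the closed backward cone of $x_-$. So their remaining parts in $\{t \le T_-\}$ form a compact set spacelike to $x_-$, near which $\rho_n \to 0$ in $L^1$. What is left is a compact subset of the strip, to which \eqref{LocalConv} applies. Hence
$$
  w_n \to \Phi := G\ip{\beta\Psi}{\Psi}
$$
in $L^1_{\mathrm{loc}}(W)$, and by the $L^{5/2}$ bound also in $L^2_{\mathrm{loc}}(W)$. It follows that $U = \Phi\beta\Psi$ in the strip. The bound on the charge follows from weak lower semicontinuity, so (a) is proved.

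For (b), multiply \eqref{rho} by $\one_{H_n}$. Lemma \ref{CutLemma}, \eqref{Far} and \eqref{Regular} then show that $V(G(\one_{H_n}\rho_n);\Omega)$ is bounded. If $T_n'$ is close enough to $T$, a subsequence of these functions converges to $\Phi$ almost everywhere in $\Omega\cap W$. Since $\Phi=0$ almost everywhere in the strip outside $W$, Fatou's lemma along each curve gives (b). \qed

\section{Proof of Theorem \ref{Thm4}}\label{MaxProof}

Fix a system of dyadic caps on $\Sph$, obtained by projecting the small dyadic squares on the faces of a cube. We write $\theta$ for the dyadic size of a cap $\kappa$. For dyadic $\mu>0$, let $\chi_{\mu,\kappa}$ be obtained by restricting $Z$ in \eqref{Plane} to $\mu \le \abs{\lambda}<2\mu$, $\omega\in\kappa$. Let $Z_\mu(\omega)$ be the $L^2$ norm of $Z(\cdot,\omega)$ on $\mu \le \abs{\lambda}<2\mu$, and put
$$
  d_{\mu,\kappa} = \theta^{-1/9}\norm{Z_\mu}_{L^{9/5}(\kappa)} .
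$$
We use the following inequality of B\'egout and Vargas \cite[Theorem 1.3]{BV}, which extends one in \cite{MVV}. If $1<p<2<s$, then
$$
  \sum_\kappa\bigl(\abs{\kappa}^{1/2-1/p}\norm{F}_{L^p(\kappa)}\bigr)^s \lesssim \norm{F}_{L^2(\R^2)}^s,
$$
where the sum runs over all dyadic squares. With $p=9/5$ and $s=27/10$, it gives
\begin{equation}\label{BV}
  \sum_{\mu,\kappa}d_{\mu,\kappa}^{27/10} \lesssim \norm{\chi}^{27/10}.
\end{equation}

\subsection{A single piece}

Split $\xx = (x_\parallel,x_\perp)$ along the centre of $\kappa$, and let
$$
  \Lambda : (t-x_\parallel,\ x_\perp,\ t+x_\parallel) \mapsto \bigl(\mu(t-x_\parallel),\ \mu\theta x_\perp,\ \mu\theta^2(t+x_\parallel)\bigr).
$$
This is a boost followed by dilation by $\mu\theta$. Define $u(\Lambda x) = (\mu^{3/2}\theta)^{-1}\chi_{\mu,\kappa}(x)$. Then $u$ solves the wave equation and has frequencies of size $\sim1$. Strichartz's estimate gives $\norm{u}_{L^4} \lesssim \norm{Z_\mu}_{L^2(\kappa)}$, and the Cauchy-Schwarz inequality gives $\norm{u}_{L^\infty} \lesssim \theta^{-1}\norm{Z_\mu}_{L^1(\kappa)}$. By interpolation, $\norm{u}_{L^{9/2}(\R^{1+3})} \lesssim d_{\mu,\kappa}$. The same bound holds for
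$$
  u^\sharp = \abs{u}*(1+\abs{\cdot})^{-10},
$$
a function whose values at points a unit distance apart are comparable.

Each spinor entry of $u(x')$ is the inner product of $\chi$ with a free wave of bounded norm. Pull this wave back by the frame $g = \Lambda^{-1}(\cdot+x')$. Its profile $Z$ is then supported in a uniformly Lipschitz region where $\abs{\lambda} \sim 1$, and is uniformly bounded in $C^1$ there. For the spinor factor, this holds because $P_+(\omega)$ varies by $O(\theta)$ on $\kappa$, while the eigenvalues of the spinor matrix of the boost are $\theta^{\pm1/2}$. These waves therefore lie in a compact set, which we take as $\Pk$. Since $\abs{g} \sim (\mu\theta^2)^{-1}$, the numbers
$$
  b_{\mu,\kappa} = \sup_{\Lambda\Omega}u^\sharp, \qquad \delta_{\mu,\theta} = \min\bigl(1,(t_1-t_0)\mu\theta^2\bigr)
$$
satisfy $\delta_{\mu,\theta}\,b_{\mu,\kappa} \lesssim b_\Omega(\chi)$.

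Write $\omega\sim\kappa$ if $\dist(\omega,\kappa) \sim \theta$. For such $\omega$ we have
$$
  I_{\chi_{\mu,\kappa}}(y,r,\omega) = \Xi(y-rn)-\Xi(y),
$$
where $\Xi$ is obtained from $\chi_{\mu,\kappa}$ by multiplying $Z(\lambda,\omega')$ by
$$
  \frac{P_-(\omega)P_+(\omega')}{i\lambda(1-\omega\cdot\omega')}.
$$
This is $(\mu\theta)^{-1}$ times a symbol with bounded derivatives in the rescaled frequency variables. Hence $\abs{\Xi} \lesssim \mu^{1/2}u^\sharp\circ\Lambda$. So for $y$ and $y-rn$ in $\Omega$,
$$
  \abs{I_{\chi_{\mu,\kappa}}(y,r,\omega)} \lesssim \mu^{1/2}b_{\mu,\kappa}^{1/10}H_{\mu,\kappa}(y,\omega),
  \qquad
  H_{\mu,\kappa} = \sup_{r\ge0}\,u^\sharp\bigl(\Lambda(y-rn)\bigr)^{9/10}.
$$

Now $H_{\mu,\kappa}^5$ is bounded by the integral of $(u^\sharp)^{9/2}$ along the image ray. The map induced by $\Lambda$ on directions $\omega\sim\kappa$ has Jacobian $\sim\theta^{-2}$. Therefore
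$$
  \theta^{-2}\int_{\omega\sim\kappa}H_{\mu,\kappa}^5\,d\omega \lesssim \bigl((u^\sharp)^{9/2}*k\bigr)(\Lambda y),
$$
where $k$ equals $(1+\abs{x})^{-2}$ on a unit neighbourhood of the light cone and vanishes elsewhere. This kernel is in $L^p(\R^{1+3})$ for $p>3/2$. The right side is essentially constant on unit balls, and $\Lambda S$ is a slab of thickness $\sim(t_1-t_0)\mu\theta^2$. So by Young's and H\"older's inequalities, for $15/2<p\le10$ and $3 \le q \le 5$,
\begin{equation}\label{OnePiece}
  \norm{H_{\mu,\kappa}}_{L^p(\Omega;L^q(\omega\sim\kappa))} \lesssim \theta^{2/q}(\mu\theta)^{-4/p}\,\delta_{\mu,\theta}^{1/10}\,d_{\mu,\kappa}^{9/10}.
\end{equation}

\subsection{Summation}

For each $\omega$, the set $\Sph\setminus\{\omega\}$ has a Whitney decomposition into caps with $\omega\sim\kappa$. Hence $\Mx[\chi] \lesssim \Vert\sum_{\mu,\theta}F_{\mu,\theta}\Vert_4$ on $\Omega$, where
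$$
  F_{\mu,\theta} = \mu^{1/2}\sum_{\kappa\text{ of size }\theta}\one_{\omega\sim\kappa}\,b_{\mu,\kappa}^{1/10}H_{\mu,\kappa}.
$$
For fixed $\theta$ the sets $\{\omega\sim\kappa\}$ have bounded overlap. Since $3 \le q \le p$, the bound \eqref{OnePiece} and Minkowski's inequality give
\begin{equation}\label{Dyadic}
  \norm{F_{\mu,\theta}}_{L^p(\Omega;L^q)} \lesssim \mu^{\frac12-\frac4p}\,\theta^{\frac2q-\frac4p}\,C_{\mu,\theta},
  \qquad
  C_{\mu,\theta}^3 = \sum_{\kappa\text{ of size }\theta}(\delta_{\mu,\theta}b_{\mu,\kappa})^{3/10}d_{\mu,\kappa}^{27/10}.
\end{equation}
The two exponents in \eqref{Dyadic} vanish at $(p,q) = (8,4)$, and they form an invertible affine function of $(1/p,1/q)$.

Index the pairs $(\mu,\theta)$ by $j = (\log_2\mu,\log_2\theta) \in \mathbb Z^2$. Given four indices, apply H\"older's inequality with $(1/p,1/q)$ moved slightly away from $(1/8,1/4)$, in opposite directions, for the two indices that are farthest apart. For some $c>0$ this gives
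$$
  \norm{F_{j_1}F_{j_2}F_{j_3}F_{j_4}}_{L^2(\Omega;L^1)} \lesssim 2^{-c\max\abs{j_l-j_{l'}}}\,C_{j_1}C_{j_2}C_{j_3}C_{j_4}.
$$
Summing, and using \eqref{BV}, we obtain
$$
  \norm{\Mx[\chi]}_{L^8(\Omega)} \lesssim \Bigl(\sum_jC_j^4\Bigr)^{1/4} \le \Bigl(\sum_jC_j^3\Bigr)^{1/3} \lesssim b_\Omega(\chi)^{1/10}\norm{\chi}^{9/10}.
$$

Finally, let $\Omega$ be bounded. Take $q=4$ in \eqref{Dyadic}, with $p$ on either side of $8$. Since $b_{\mu,\kappa} \lesssim \norm{\chi}$, we get
$$
  \norm{F_{\mu,\theta}}_{L^2(\Omega;L^4)} \le C_\Omega\min\bigl(\mu\theta,(\mu\theta)^{-1}\bigr)^{c}\,\min(1,\mu\theta^2)^{1/10}\norm{\chi},
$$
which is summable over dyadic $\mu>0$ and $\theta \le 1$. If $\chi_n \weak 0$, then $b_{\mu,\kappa} \to 0$ for each fixed $\mu$ and $\kappa$. Dominated convergence shows that $\Mx[\chi_n] \to 0$ in $L^2(\Omega)$. \qed

\begin{thebibliography}{99}

\bibitem{Bachelot} A. Bachelot, \emph{Global existence of large amplitude solutions for Dirac-Klein-Gordon systems in Minkowski space}, Lecture Notes in Math. 1402, Springer, 1989, 99--113.

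\bibitem{BV} P. B\'egout and A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. 359 (2007), 5257--5282.

\bibitem{BH} I. Bejenaru and S. Herr, \emph{On global well-posedness and scattering for the massive Dirac-Klein-Gordon system}, J. Eur. Math. Soc. 19 (2017), 2445--2467.

\bibitem{Borges} V. Borges, \emph{Modified scattering and asymptotic completeness for a massive Dirac-wave system in dimension three}, arXiv:2611.18854.

\bibitem{CDLZ} Y. Cai, S. Dong, K. Li and J. Zhao, \emph{Large data global existence for coupled massive-massless wave-type systems}, arXiv:2406.05762.

\bibitem{CH1} T. Candy and S. Herr, \emph{Transference of bilinear restriction estimates to quadratic variation norms and the Dirac-Klein-Gordon system}, arXiv:1605.04882.

\bibitem{CH2} T. Candy and S. Herr, \emph{Conditional large data scattering results for the Dirac-Klein-Gordon system}, arXiv:1709.09556.

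\bibitem{CH3} T. Candy and S. Herr, \emph{On the Majorana condition for nonlinear Dirac systems}, arXiv:1709.09568.

\bibitem{Chadam} J. M. Chadam, \emph{Global solutions of the Cauchy problem for the (classical) coupled Maxwell-Dirac equations in one space dimension}, J. Funct. Anal. 13 (1973), 173--184.

\bibitem{CG} J. M. Chadam and R. T. Glassey, \emph{On certain global solutions of the Cauchy problem for the (classical) coupled Klein-Gordon-Dirac equations in one and three space dimensions}, Arch. Rational Mech. Anal. 54 (1974), 223--237.

\bibitem{DFS} P. D'Ancona, D. Foschi and S. Selberg, \emph{Null structure and almost optimal local regularity for the Dirac-Klein-Gordon system}, J. Eur. Math. Soc. 9 (2007), 877--899.

\bibitem{EM} D. Eardley and V. Moncrief, \emph{The global existence of Yang-Mills-Higgs fields in 4-dimensional Minkowski space, I, II}, Comm. Math. Phys. 83 (1982), 171--212.

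\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, \emph{$L_{3,\infty}$-solutions of the Navier-Stokes equations and backward uniqueness}, Russian Math. Surveys 58 (2003), 211--250.

\bibitem{FLLS} R. Frank, M. Lewin, E. Lieb and R. Seiringer, \emph{Strichartz inequality for orthonormal functions}, J. Eur. Math. Soc. 16 (2014), 1507--1526.

\bibitem{GS} R. Glassey and W. Strauss, \emph{Singularity formation in a collisionless plasma could occur only at high velocities}, Arch. Rational Mech. Anal. 92 (1986), 59--90.

\bibitem{GP} A. Gr\"unrock and H. Pecher, \emph{Global solutions for the Dirac-Klein-Gordon system in two space dimensions}, Comm. Partial Differential Equations 35 (2010), 89--112.

\bibitem{LLRS} J. Lampart, L. Le Treust, S. Rota Nodari and J. Sabin, \emph{The Dirac-Klein-Gordon system in the strong coupling limit}, arXiv:2110.09087.

\bibitem{MVV} A. Moyua, A. Vargas and L. Vega, \emph{Restriction theorems and maximal operators related to oscillatory integrals in $\R^3$}, Duke Math. J. 96 (1999), 547--574.

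\bibitem{ST} S. Selberg and A. Tesfahun, \emph{Low regularity well-posedness of the Dirac-Klein-Gordon equations in one space dimension}, arXiv:math/0611718.

\bibitem{StT} J. Sterbenz and D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions} and \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010), 139--230 and 231--264.

\bibitem{Struwe} M. Struwe, \emph{Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. 56 (2003), 815--823.

\bibitem{Thaller} B. Thaller, \emph{The Dirac equation}, Springer, 1992.

\bibitem{Wang} X. Wang, \emph{On global existence of 3D charge critical Dirac-Klein-Gordon system}, arXiv:1311.6068.

\end{thebibliography}

\end{document}
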